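\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{fullpage}
\usepackage{microtype}

\title{Quadratically Many Colors Are Not Enough\\ for Robust Streaming Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\tO}{\widetilde O}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
A streaming coloring algorithm reads the edges of an $n$-vertex graph of maximum degree $\Delta$ and maintains a proper vertex coloring in small memory. It is \defn{robust} if it stays correct when the edges are chosen by an adversary who sees its colorings. Chakrabarti, Ghosh and Stoeckl proved that a robust algorithm with $\tO(n)$ bits of memory needs $\widetilde\Omega(\Delta^2)$ colors, and asked whether this bound can be matched.

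We show that it cannot. When $n$ is a large enough polynomial in $\Delta$, such an algorithm needs $\Delta^2\cdot 2^{\Omega(\sqrt{\log\Delta})}$ colors, even if it has free access to a random oracle. Our adversary is a single polynomial-time strategy that works against every algorithm.

We also give a random oracle algorithm showing that this lower bound is optimal, up to the constant in the exponent.

Both results start from the idea behind adaptive cuckoo filters, in which a collision is fixed by moving the colliding element to another hash function. The extra factor is the cost of forgetting which hash functions each element has used.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A \defn{streaming coloring algorithm} receives the edges of a graph on $n$ vertices one at a time. After each edge it must report a proper coloring of the graph so far. A bound $\Delta$ on the maximum degree is known in advance. The algorithm is \defn{semi-streaming} if it uses $\tO(n)$ bits, where $\tO$ hides factors polylogarithmic in $n$. If the stream is fixed in advance, a randomized semi-streaming algorithm can find a coloring with $\Delta+1$ colors~\cite{ACK19}.

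The problem is harder when the stream reacts to the output. Two vertices of the same color are known to be non-adjacent, so each coloring reveals something about what the algorithm has stored. An adversary can then join such vertices and force a new coloring. An algorithm that withstands every such adversary is called \defn{robust}~\cite{BJWY20}.

\paragraph{The Open Problem.}
Chakrabarti, Ghosh and Stoeckl~\cite{CGS22} proved that a robust algorithm with $K$ colors needs $\Omega(n\Delta^2/K)$ bits. A semi-streaming algorithm therefore needs $\widetilde\Omega(\Delta^2)$ colors. They posed as a major open question whether this can be matched. Assadi, Chakrabarti, Ghosh and Stoeckl~\cite{ACGS23} asked for the true number of colors, and reduced the upper bound from $O(\Delta^3)$ to $O(\Delta^{5/2})$. To our knowledge the lower bound for general algorithms has not been improved since; see~\cite{CCZ26,WZ26} for recent accounts.

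\paragraph{Fixing Collisions.}
Our starting point is the work of Kopelowitz, McCauley and Porat~\cite{KMP21} on adaptive cuckoo filters. There, each stored element has its own \defn{hash index}. When a query collides with an element, that element moves to its next hash function. They also show how to attack such a filter. The adversary picks a random set of queries and replays it for several rounds, which drives some element through all of its hash functions.

A monochromatic edge is a collision of the same kind. An algorithm can hash the vertices to bins, give each bin its own palette, and store the edges inside bins. Once the adversary has seen and attacked the bin of a vertex, that vertex must move to a hash function that it has not used before. We adapt the attack of~\cite{KMP21} to this setting, replaying collisions on a nested family of random sets. A general algorithm need not have any hash functions. Much of our proof therefore goes into recovering bins, and the rule that a vertex uses each bin once, from the outputs alone.

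\paragraph{The Cost of Forgetting.}
The following informal picture explains the bound. Think of a bin as a supply of pairs that may safely share a color. Suppose that time is divided into phases, and that in each phase a random half of the vertices is attacked. The first phase to use the bin can take half of its vertices, the next a quarter, and so on. Together they use only $\frac14+\frac1{16}+\cdots=\frac13$ of its pairs.

Now nest this pattern $L$ levels deep. An algorithm that remembers which vertices have used the bin gets about a $2^{-L}$ fraction of the pairs. An algorithm with small memory does not remember this. At the end of a phase it must give up on every vertex that \emph{might} have used the bin. It then loses a factor of $3$ at each level and gets a $3^{-L}$ fraction. The degree bound leaves room for $L=\Theta(\sqrt{\log\Delta})$ levels.

\subsection{Results}

Our main result, Theorem~\ref{thm:lower} in Section~\ref{sec:lower}, answers the question of~\cite{CGS22} in the negative. Let $n=\Delta^c$ for any constant $c\geq 6$. We prove that a robust semi-streaming algorithm needs
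\[
\Delta^2\cdot 2^{\Omega(\sqrt{\log\Delta})}
\]
colors, which exceeds $\Delta^2$ by more than any polylogarithmic factor. The same theorem shows that $\tO(\Delta^2)$ colors require $n\cdot 2^{\Omega(\sqrt{\log n})}$ bits.

The bound holds for algorithms with a free random oracle, and for any constant success probability. The adversary, described in Section~\ref{sec:adversary}, runs in polynomial time and does not depend on the algorithm. Cryptographic assumptions therefore cannot get around it.

In Section~\ref{sec:upper} we show that the lower bound is tight. We give a random oracle algorithm with $O(n\log^2 n)$ bits and $\Delta^2\cdot 2^{O(\sqrt{\log\Delta})}\log^3 n$ colors. In this model, and for $n=\Delta^c$, the optimal number of colors is thus $\Delta^2\cdot 2^{\Theta(\sqrt{\log\Delta})}$. We do not determine the constant in the exponent, and we make no claim about the algorithm's running time.

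\subsection{Related Work}

The proof in~\cite{CGS22} hides a random graph in the stream, and then extracts many non-edges by repeatedly inserting monochromatic pairs. We keep this outline and its final counting argument. The new step is to show that restarting our adversary from the same memory state yields new non-edges many times over. Our rule of doubling the insertion probability of a repeated pair is a form of iterative reweighting~\cite{Welzl88}.

Deterministic semi-streaming algorithms need $\exp(\Delta^{\Omega(1)})$ colors~\cite{ACS22}. The $O(\Delta^{5/2})$-color algorithm of~\cite{ACGS23} uses a random oracle, and the same paper obtains $O(\Delta^3)$ colors without one. Chakrabarti and Stoeckl~\cite{CS24} compare the ways in which a robust algorithm can access randomness. Our lower bound is for the strongest of their models.

Our algorithm uses several known ingredients: random partitions with separate palettes~\cite{BG18}, switching to unrevealed randomness~\cite{BJWY20}, and, from~\cite{CGS22,ACGS23}, an edge buffer and randomness selected according to vertex degrees. Its bookkeeping over several time scales is close to that used by Chechik, Chen and Zhang~\cite{CCZ25} for streaming edge coloring. Per-element hash selectors for filters go back to Mitzenmacher, Pontarelli and Reviriego~\cite{MPR18}.

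\section{The Halving Adversary}
\label{sec:adversary}

This section defines the model and the adversary. Appendix~\ref{sec:symbols} lists the symbols used in the lower bound.

\subsection{Model}

Let $V$ be the set of $n$ vertices. A \defn{pair} is a two-element subset of $V$. A deterministic algorithm with $b$ bits and $K$ colors is an automaton with at most $2^b$ states. It has a transition for every state and every pair, and each state determines a coloring $V\to[K]$.

A \defn{random oracle algorithm} is a probability distribution over such automata~\cite{CS24}. The adversary does not see which automaton was drawn. This model includes algorithms that toss fresh coins or know the current time, at a cost of $O(\log n)$ bits for a counter.

A stream is \defn{legal} if it repeats no edge and has maximum degree at most $\Delta$. The adversary produces a legal stream, and sees the coloring after each edge. It \defn{wins} if some coloring is not proper.

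\subsection{Parameters}
\label{sec:parameters}

In this section and the next, asymptotics are for $\Delta\to\infty$, and inequalities are claimed for sufficiently large $\Delta$. Logarithms are base $2$, and $\log n$ is rounded up to an integer. Set
\[
L=\left\lfloor \tfrac1{12}\sqrt{\log\Delta}\right\rfloor,\qquad q=2^L,\qquad W=q^8,\qquad N=W^L,\qquad s=\lfloor q^{1/10}\rfloor .
\]
We assume that $n\geq\Delta^6$ and $\log n\leq q^{1/10}$. We consider algorithms with $sn$ bits and $K=s\Delta^2$ colors. Set
\[
m=\left\lfloor\frac{n}{4qK}\right\rfloor,\qquad
\tau=\left\lfloor\frac{q\Delta}{100N\log n}\right\rfloor,\qquad
d=16\tau\log n .
\]
Since $q=\Delta^{o(1)}$ and $\Delta\geq 2^{144L^2}=N^{18}$, we have
\begin{equation}
\label{eq:params}
N^{17}\leq\tau\leq\Delta,\qquad \tau^3\leq m,\qquad 4qKm\leq n\leq 8qKm .
\end{equation}

\subsection{Adversary Operations}
\label{sec:operations}

\paragraph{Hiding a graph.}
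The adversary first inserts a random graph $G_0$, which contains each pair independently with probability $\Delta/(4n)$.

\paragraph{Choosing active sets.}
It then traverses a complete $W$-ary tree of depth $L$ in depth-first order. The leaves are numbered $1,\ldots,N$ in this order. Each node $\nu$ has an \defn{active set} $A_\nu$, which is $V$ at the root. On entering a child $\mu$ of $\nu$, the adversary forms $A_\mu$ by keeping each vertex of $A_\nu$ independently with probability $1/2$.

\paragraph{Attacking a leaf.}
At a leaf $\ell$ the adversary plays $\tau$ \defn{rounds}. A vertex is \defn{retired} for the rest of the leaf once it has received $d$ edges during that leaf. Each round has two steps.
\begin{enumerate}
\item Read the current coloring. By a fixed rule, choose $K$ disjoint monochromatic sets, each consisting of $m$ unretired vertices of $A_\ell$. We call these sets \defn{groups}. If this is impossible, the round \defn{stalls} and does nothing.
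\item Go through the pairs inside the groups in a fixed order, skipping any pair with an endpoint that has retired in the meantime. If this is the $i$th group of the leaf to contain the pair, toss a coin with heads probability $\min\{1,2^{i-1}/m\}$. On heads, insert the pair as an edge.
\end{enumerate}

\paragraph{Runs.}
The actual adversary stops once it has won, and it stops rather than make the stream illegal. For the analysis we ignore both stopping rules, and call the resulting traversal a \defn{run}. A run is \defn{clean} if no round stalls and every group is an independent set of the current graph when it is formed. A clean run has $\Gamma=N\tau K$ groups.

The random choices of a run are read from a \defn{tape}. The tape has a fair bit for each node and vertex, and a uniform number in $[0,1]$ for each leaf, round and pair. We will often use the following property of a run against a fixed automaton.
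\begin{quote}
$(*)$\quad The groups formed after leaf $t$ are determined by the state after leaf $t$, the active sets of the common ancestors of leaves $t$ and $t+1$, and the part of the tape for the nodes entered later.
\end{quote}
Likewise, all groups of a run are determined by the tape and the state after $G_0$.

\section{Bounding the Number of Colors from Below}
\label{sec:lower}

We now show that the halving adversary defeats every algorithm whose memory is close to $n$ and whose number of colors is close to $\Delta^2$.

\begin{theorem}
\label{thm:lower}
Let $F=2^{\sqrt{\log\Delta}/130}$, and suppose that $\Delta^6\leq n\leq 2^F$. Against any random oracle algorithm with at most $nF$ bits and at most $\Delta^2F$ colors, the halving adversary wins with probability $1-o(1)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:lower}}

We have $F+1\leq q^{1/10}$, so the assumptions of Section~\ref{sec:parameters} hold. The adversary does not depend on the algorithm, so it suffices to prove the theorem for a fixed automaton. All of our $o(1)$ terms depend only on $\Delta$.

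The proof has four parts. We first show that the algorithm can only survive through a clean run. We then compare a run with the groups of earlier runs, which play the role of bins, and show that a vertex rarely uses a bin twice. Next we prove the loss of a factor $3$ per level. Finally we collect more non-edges of $G_0$ than the memory can account for.

We use Ville's inequality: a nonnegative supermartingale that starts at $z$ ever reaches $x$ with probability at most $z/x$. The \defn{weight} of a coin is its probability of heads.

\begin{lemma}
\label{lem:coins}
Suppose that coins are tossed in sequence, with weights that may depend on the past.
\begin{enumerate}
\item[(a)] The probability that at some time the total weight is at least $x$ and all coins have been tails is at most $e^{-x}$.
\item[(b)] The probability that at some time the total weight is at most $x$ and there have been at least $h$ heads is at most $e^x2^{-h}$.
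\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be the total weight and $z$ the number of heads so far. Since $(1-p)e^p\leq1$ and $(1+p)e^{-p}\leq 1$, both $\mathbf 1[z=0]\,e^w$ and $2^ze^{-w}$ are supermartingales. They start at $1$, so Ville's inequality gives both claims.
\end{proof}

\paragraph{Clean Runs.}
Doubling the weights might seem to exhaust the degree bound. It does not, because a proper coloring cannot have many heavy monochromatic pairs.

\begin{lemma}
\label{lem:clean}
With probability $1-o(1)$, the run is clean or the adversary wins.
\end{lemma}
\begin{proof}
By Chernoff and union bounds, the following hold with probability $1-o(1)$. The graph $G_0$ has maximum degree at most $\Delta/2$. Every leaf has at least $3n/(4q)$ active vertices. Every vertex is active in at most $(1+1/L)W/2$ children of any node. For the last statement there are at most $nN$ events, each failing with probability at most $e^{-W/(2L^2)}$.

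Each vertex is then active in at most $3N/q$ leaves, so its degree is at most $\Delta/2+3Nd/q\leq\Delta$. Consider the first round that makes the run unclean. All earlier groups were independent sets, so the stream so far is legal. If the round forms a group that is not independent, the adversary has won. It remains to show that this round is unlikely to stall.

Fix a leaf, and consider only its coins. There are at most $n^{Km}$ ways to choose $K$ groups. Apply Lemma~\ref{lem:coins}(a) to the coins of the pairs inside each such choice. Except with probability $n^{-Km}$, no choice ever has all tails and total weight at least $2Km\ln n$.

Now take a round whose groups are independent sets. A pair inside these groups has unretired endpoints. It therefore received a coin at each earlier appearance in the leaf, and each of those coins was tails. Its new coin has weight $1/m$, or at most twice the weight of its previous coin. The total weight of the round is thus at most
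\[
Km/2+4Km\ln n\leq (n/q)\log n .
\]
Let $x=\tau(n/q)\log n$. By Lemma~\ref{lem:coins}(b), except with probability $(e/4)^x$, the leaf inserts at most $2x$ edges while its groups remain independent. At most $4x/d=n/(4q)$ vertices then retire, which leaves at least $n/(2q)\geq 2Km$ unretired active vertices. Cutting each color class of these vertices into sets of size $m$ wastes fewer than $Km$ of them, so $K$ groups can be formed. A union bound over the $N$ leaves completes the proof.
\end{proof}

Our goal is now to show that the run is clean with probability $o(1)$. From here through Lemma~\ref{lem:new}, we fix $G_0$ arbitrarily.

Let $Y_\ell$ be the set of pairs inside the groups of leaf $\ell$. Write $Y_{>\ell}=\bigcup_{\ell'>\ell}Y_{\ell'}$ and $Y=\bigcup_\ell Y_\ell$. The next lemma says that pairs are seldom reused, either within a leaf or between leaves.

\begin{lemma}
\label{lem:overlap}
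In a clean run, each pair lies in at most $\log n$ groups of any one leaf. Moreover, with probability at least $1-Ne^{-n}$, the run is unclean or satisfies
\begin{equation}
\label{eq:overlap}
|Y_\ell\cap Y_{>\ell}|\leq 3snm\ \text{ for all $\ell$},\qquad\text{and}\qquad |Y|\geq\frac{\Gamma m^2}{4\log n}.
\end{equation}
\end{lemma}
\begin{proof}
At its $(\lceil\log m\rceil+1)$st appearance in a leaf, a pair is inserted or has an endpoint that retires. In a clean run it cannot appear in that leaf again. This proves the first claim.

Fix $\ell$, and fix the whole tape except for the coins of leaf $\ell$. By $(*)$, the set $Y_{>\ell}$ is one of $2^{sn}$ fixed sets. Apply Lemma~\ref{lem:coins}(a) to the coins that leaf $\ell$ tosses for each of these sets. Except with probability $2^{sn}e^{-2sn}\leq e^{-n}$, every one of them that gets only tails has total weight below $2sn$. In a clean run $Y_{>\ell}$ gets only tails, so at most $2snm$ of its pairs receive a coin in leaf $\ell$.

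A pair of $Y_\ell$ receives no coin only if an endpoint retired during the round in which the pair first appeared. There are at most $nm$ such pairs. This gives the first bound in~\eqref{eq:overlap}. The second follows from it and~\eqref{eq:params}:
\[
|Y|=\sum_\ell|Y_\ell\setminus Y_{>\ell}|\geq N\left(\frac{\tau K\binom m2}{\log n}-24sqKm^2\right)\geq\frac{\Gamma m^2}{4\log n}.\qedhere
\]
\end{proof}

\paragraph{Recovering the Bins.}
Let $J=\lfloor 3^L/(16\log n)\rfloor$. Fix any $j$ clean runs, where $1\leq j\leq J$, and let $\cS$ be the list of their $j\Gamma$ groups. We call the members of $\cS$ \defn{bins}. By Lemma~\ref{lem:overlap}, each pair lies in at most $jN\log n$ bins. Also, $|\cS|\leq\Delta^{3+o(1)}$. We study how a fresh run meets these bins.

An \defn{incidence} is a choice $(S,v)$ of a bin $S$ and a vertex $v\in S$. For a leaf $\ell$, define
\[
r_\ell(S,v)=\sum_{\substack{I\text{ a group of }\ell\\ v\in I}}|I\cap S|,
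\qquad
P_\ell(S)=\{v\in S\mid r_\ell(S,v)\geq m/N^2\}.
\]
We say that $v$ \defn{uses} $S$ at leaf $\ell$ if $v\in P_\ell(S)$. Lemma~\ref{lem:overlap} says that two leaves share few pairs. Because the groups are large, it follows that inside a typical bin they share few \emph{vertices}.

\begin{lemma}
\label{lem:once}
Let $(S,v)$ be a uniformly random incidence, independent of the run. The probability that the run is clean and $v$ uses $S$ at two different leaves is at most $N^{-2}$.
\end{lemma}
\begin{proof}
Fix a clean run satisfying~\eqref{eq:overlap}, and two leaves $\ell<\ell'$. Let $I$ and $I'$ range over their respective groups. For a bin $S$, the Cauchy--Schwarz inequality gives
\begin{align*}
\frac{m^2}{N^4}\,|P_\ell(S)\cap P_{\ell'}(S)|
&\leq\sum_{v\in S}r_\ell(S,v)\,r_{\ell'}(S,v)
=\sum_{I,I'}|I\cap S|\,|I'\cap S|\,|I\cap I'\cap S|\\
&\leq\Big(\sum_I|I\cap S|^2\Big)^{1/2}\Big(\sum_{I'}|I'\cap S|^2\Big)^{1/2}\Big(\sum_{I,I'}|I\cap I'\cap S|^2\Big)^{1/2}.
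\end{align*}
In one leaf, a vertex lies in at most $\tau$ groups and a pair lies in at most $\log n$. Each of the first two sums on the last line is therefore at most $m\tau+m^2\log n\leq2m^2\log n$. The third is at most $m\tau^2+2z(S)\log^2n$, where $z(S)$ is the number of pairs of $Y_\ell\cap Y_{\ell'}$ inside $S$.

By~\eqref{eq:overlap} and~\eqref{eq:params}, the average of $z(S)$ over the bins is at most
\[
\frac{3snm\cdot jN\log n}{jN\tau K}\leq\frac{24sqm^2\log n}{\tau}.
\]
Also, $m\tau^2\leq m^2/\tau$. By concavity of the square root, the average of $|P_\ell(S)\cap P_{\ell'}(S)|/m$ is at most
\[
2N^4\log n\cdot\left(\frac{49\,sq\log^3n}{\tau}\right)^{1/2}\leq\frac{qN^4}{\sqrt\tau}\leq qN^{-9/2}.
\]
Sum over $\ell<\ell'$, and add the failure probability of Lemma~\ref{lem:overlap}. The result is at most $qN^{-5/2}+Ne^{-n}\leq N^{-2}$.
\end{proof}

\paragraph{Giving Up on a Vertex.}
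We next define when the algorithm gives up on using a bin for a vertex. For $0\leq t\leq N$, let
\[
y_t(S,v)=\Pr\big[\text{the run is clean and $v$ uses $S$ at a leaf after $t$}\ \big|\ \text{the history through leaf $t$}\big].
\]
The events shrink as $t$ grows, so $y_t(S,v)$ is a nonnegative supermartingale.

We need a version of $y_t$ with a short description. Draw $\Delta$ further independent tapes. A \defn{trial from $t$} follows the actual run through leaf $t$, and then reads one of these tapes at all nodes entered later. Let $\hat y_t(S,v)$ be the fraction of the $\Delta$ trials from $t$ that are clean and in which $v$ uses $S$ at a leaf after $t$.

Let $\eta_i=q^{-3i}$. Consider a node $\nu$ at depth $k$, with the root at depth $0$, whose leaves are $t+1,\ldots,t'$. Define
\[
D_\nu(S)=\{v\in S\mid \hat y_t(S,v)\geq\eta_{L+1-k}\ \text{ and }\ \hat y_{t'}(S,v)<\eta_{L+2+k}\}.
\]
These are the vertices whose chance of using $S$ is lost during $\nu$.

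An incidence $(S,v)$ is \defn{irregular} if it meets one of the following criteria.
\begin{enumerate}
\item\label{crit:rise} There are $t\leq t'$ and $1\leq i\leq2L+1$ with $\hat y_t(S,v)<\eta_{i+1}$ and $\hat y_{t'}(S,v)\geq\eta_i$.
\item\label{crit:use} There is a leaf $\ell$ with $v\in P_\ell(S)\setminus D_\ell(S)$.
\end{enumerate}
Let $X(S)$ be the set of $v\in S$ for which $(S,v)$ is irregular. Outside $X(S)$, the sets $D_\nu(S)$ are nested like the tree.

\begin{lemma}
\label{lem:nested}
Let $v\in S\setminus X(S)$, and let $\mu$ be a child of $\nu$. If $v\in D_\mu(S)$, then $v\in D_\nu(S)$, and $v\notin D_{\mu'}(S)$ for every other child $\mu'$ of $\nu$.
\end{lemma}
\begin{proof}
Let $\nu$ have depth $k$. We use three times that Criterion~\ref{crit:rise} fails. At the start of $\mu$ we have $\hat y\geq\eta_{L-k}$, so at the start of $\nu$ we have $\hat y\geq\eta_{L+1-k}$. At the end of $\mu$ we have $\hat y<\eta_{L+3+k}$, so at the end of $\nu$ we have $\hat y<\eta_{L+2+k}$. Hence $v\in D_\nu(S)$. If $v$ belonged to the sets of two children, then $\hat y$ would be below $\eta_{L+2}$ at the end of the first, and at least $\eta_{L+1}$ at the start of the second. This is also excluded.
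\end{proof}

\begin{lemma}
\label{lem:irregular}
With probability $1-o(1)$, the run is unclean or $\sum_{S\in\cS}|X(S)|\leq q^{-2}m|\cS|$.
\end{lemma}
\begin{proof}
Let $\eta=\eta_{2L+2}$, and note that $\eta\geq1/N$. Given the history through leaf $t$, the trials from $t$ are independent and distributed like the actual run. By Hoeffding's inequality, $|\hat y_t(S,v)-y_t(S,v)|>\eta/2$ has probability at most $2e^{-\Delta/(2N^2)}$. There are at most $n^3$ choices of $(t,S,v)$. So with probability $1-o(1)$, all estimates are within $\eta/2$. Let $\mathcal E$ be the event that this holds and the run is clean. We bound the probability that $\mathcal E$ holds and a random incidence is irregular.

\textbf{Criterion~\ref{crit:rise}:} On $\mathcal E$, the supermartingale $y$ must fall below $3\eta_{i+1}/2$ and later reach $\eta_i/2$. Apply Ville's inequality from the first time it falls below $3\eta_{i+1}/2$. This gives probability at most $3q^{-3}$ for each $i$.

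\textbf{Criterion~\ref{crit:use}:} On $\mathcal E$, the vertex $v$ uses $S$ at a leaf $\ell$ with $y_{\ell-1}<2\eta_1$ or with $y_\ell\geq\eta/2$. For the first case, stop when $y$ first falls below $2\eta_1$. By the definition of $y$, the probability of a clean run with a later use is at most $2\eta_1=2q^{-3}$. For the second case, stop at the first leaf $\ell$ at which $v$ uses $S$ and $y_\ell\geq\eta/2$. Given that we stop, with probability at least $\eta/2$ the run is clean and $v$ uses $S$ twice. By Lemma~\ref{lem:once}, we stop with probability at most $2N^{-2}/\eta\leq2/N$.

The total is $O(Lq^{-3})$. By Markov's inequality, the probability that $\mathcal E$ holds and more than a $q^{-2}$ fraction of the incidences are irregular is $O(L/q)=o(1)$.
\end{proof}

\paragraph{Forgetting.}
At the end of a node, the algorithm may remember small parts of the active sets of its children. We remove these parts from the top of the tree down. This gives each node $\nu$ a set $C_\nu\subseteq A_\nu$ of \defn{forgotten} vertices, where $C_\nu=V$ at the root.

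Let $\mu$ be a child of $\nu$. For each bin $S$, let
\[
T_\mu(S)=\big(D_\nu(S)\cap C_\nu\big)\setminus\bigcup_{\mu'\text{ an earlier child of }\nu}D_{\mu'}(S).
\]
The \defn{excess} of a set $Z\subseteq A_\nu$ at $\mu$ is $|Z\cap A_\mu|-|Z|/2$. Start with $R_\mu=\emptyset$. While there is a bin $S$ for which $T_\mu(S)\setminus R_\mu$ has excess more than $q^{-2}m$, add $T_\mu(S)$ to $R_\mu$. When this ends, set
\[
C_\mu=(C_\nu\cap A_\mu)\setminus R_\mu .
\]
Each step adds at most $m$ vertices and more than $q^{-2}m$ excess. Hence $R_\mu$ has excess at least $q^{-2}|R_\mu|$. The memory bound now forces these sets to be small.

\begin{lemma}
\label{lem:forget}
With probability $1-o(1)$, every internal node $\nu$ satisfies $\sum_{\mu}|R_\mu|\leq Wnq^{-3/2}$, where the sum is over the children of $\nu$.
\end{lemma}
\begin{proof}
Fix $\nu$, the trial tapes, and the history up to and including the choice of $A_\nu$. Consider an advice string that records the following.
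\begin{itemize}
\item For $\nu$ and each of its ancestors: the state at the end of that node, and $\Delta$ bits telling which trials from that time are clean.
\item For each non-root node $\mu$ that is on the path to $\nu$ or is a child of $\nu$: $|\cS|$ bits telling which sets $T_\mu(S)$ were added to $R_\mu$.
\end{itemize}
Its length is at most $L(sn+\Delta)+(L+W)|\cS|\leq qn$.

We claim that for each child $\mu$ of $\nu$, the set $R_\mu$ can be computed from the advice and the history \emph{before} $A_\mu$ is drawn. That history gives $\hat y_t$ for all times $t$ already reached. By $(*)$, the advice gives $\hat y$ at the end of $\nu$ and of each ancestor, since the active sets needed to simulate those trials belong to proper ancestors of $\nu$. We can therefore compute the sets $D(S)$ for $\nu$, for its ancestors, and for all completed nodes. Going down from the root, we then compute the sets $T(S)$, $R$ and $C$ along the path to $\nu$. Finally we compute the sets $T_\mu(S)$ and $R_\mu$.

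Now run this computation with an arbitrary fixed advice string. For each child $\mu$ it names a subset of $A_\nu$ before $A_\mu$ is drawn. The total excess of these subsets is a sum of at most $Wn$ martingale differences, each in $[-1/2,1/2]$. By the Azuma--Hoeffding inequality, it exceeds $n\sqrt{qW}$ with probability at most $e^{-2qn}$. Take a union bound over the at most $2^{qn}$ advice strings and the at most $N$ internal nodes. With probability $1-o(1)$, every $\nu$ has
\[
\sum_\mu|R_\mu|\leq q^2\cdot n\sqrt{qW}=Wnq^{-3/2}.\qedhere
\]
\end{proof}

We can now prove the loss of a factor $3$ per level, using a potential function. For a bin $S$ and a node $\nu$, let $x_\nu(S)=|(D_\nu(S)\cap C_\nu)\setminus X(S)|$.

\begin{lemma}
\label{lem:third}
Every bin $S$ satisfies $\sum_{\ell=1}^N x_\ell(S)^2\leq(3^{-L}+2q^{-2})m^2+m|X(S)|$.
\end{lemma}
\begin{proof}
We omit $S$ from the notation, and set $\beta=q^{-2}m+|X|/2$. Let $\nu$ have children $\mu_1,\ldots,\mu_W$ in order. By Lemma~\ref{lem:nested}, the sets counted by the $x_{\mu_i}$ are disjoint subsets of the set counted by $x_\nu$. So $a_i=x_\nu-x_{\mu_1}-\cdots-x_{\mu_i}$ is nonnegative, and $|T_{\mu_i}|\leq a_{i-1}+|X|$.

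By Lemma~\ref{lem:nested} again, the set counted by $x_{\mu_i}$ lies in $(T_{\mu_i}\setminus R_{\mu_i})\cap A_{\mu_i}$. The set $T_{\mu_i}\setminus R_{\mu_i}$ has excess at most $q^{-2}m$, so $x_{\mu_i}\leq a_{i-1}/2+\beta$. It follows that
\[
a_{i-1}^2-a_i^2=x_{\mu_i}(2a_{i-1}-x_{\mu_i})\geq3x_{\mu_i}^2-4\beta x_{\mu_i}.
\]
Summing over $i$ gives $3\sum_ix_{\mu_i}^2\leq x_\nu^2+4\beta x_\nu$.

Let $\Phi(k)$ be the sum of $x_\nu^2$ over the nodes at depth $k$. The values $x_\nu$ at any one depth sum to at most $m$. Hence $\Phi(0)\leq m^2$ and $\Phi(k+1)\leq\Phi(k)/3+4\beta m/3$. This gives $\Phi(L)\leq3^{-L}m^2+2\beta m$.
\end{proof}

\paragraph{Collecting Non-Edges.}
Together, these lemmas show that $J$ runs are too few to cover the pairs of a fresh run.

\begin{lemma}
\label{lem:new}
Let $\cS$ be the list of groups of at most $J$ clean runs. With probability $1-o(1)$, a fresh run is unclean, or its set $Y$ has at least $\Gamma m^2/(8\log n)$ pairs that lie in no member of $\cS$.
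\end{lemma}
\begin{proof}
If $\cS$ is empty, this follows from Lemma~\ref{lem:overlap}. Otherwise, consider a clean run for which the bounds of Lemmas~\ref{lem:overlap}, \ref{lem:irregular} and~\ref{lem:forget} hold. Take a pair of $Y$ that lies in a bin $S$, and a leaf $\ell$ such that the pair is in $Y_\ell$. We count such pairs in four cases.
\begin{enumerate}
\item \emph{An endpoint is outside $C_\ell$.} This endpoint is in $A_\ell$, so it lies in $R_\mu$ for some $\mu$ on the path to $\ell$. By Lemma~\ref{lem:forget}, each depth accounts for at most $Nnq^{-3/2}$ choices of leaf and vertex. Each choice accounts for at most $\tau m$ pairs. By~\eqref{eq:params}, there are at most $LNnq^{-3/2}\tau m\leq8Lq^{-1/2}\Gamma m^2$ such pairs in total.
\item \emph{An endpoint $v$ is outside $P_\ell(S)$.} Then $v$ lies in at most $r_\ell(S,v)<m/N^2$ pairs of $Y_\ell$ inside $S$. Summing over $v$ and $\ell$ gives at most $m^2/N$ pairs for this bin.
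\item \emph{An endpoint is in $X(S)$.} This gives at most $m|X(S)|$ pairs for this bin.
\item \emph{None of the above.} Since Criterion~\ref{crit:use} fails, both endpoints lie in the set counted by $x_\ell(S)$. This gives at most $\frac12\sum_\ell x_\ell(S)^2$ pairs for this bin.
\end{enumerate}
By Lemmas~\ref{lem:irregular} and~\ref{lem:third}, the last three cases contribute at most
\[
\left(\tfrac12\,3^{-L}+\tfrac52\,q^{-2}+N^{-1}\right)m^2|\cS|\leq3^{-L}J\Gamma m^2\leq\frac{\Gamma m^2}{16\log n},
\]
where we used $q^{-2}=4^{-L}$. The first case also contributes at most $\Gamma m^2/(16\log n)$, because $\log n\leq q^{1/10}$. Subtracting both from the bound on $|Y|$ in~\eqref{eq:overlap} proves the lemma.
\end{proof}

We now let $G_0$ be random again. Suppose for contradiction that, for some constant $\alpha>0$ and arbitrarily large $\Delta$, some automaton has a clean run with probability at least $2\alpha$. Then with probability at least $\alpha$ over $G_0$, the run is clean with conditional probability at least $\alpha$. Call such a $G_0$ \defn{favorable}.

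Draw $\Delta$ independent tapes, and perform one run with each, always starting from the state after $G_0$. Go through the runs in order. \defn{Keep} a run if it is clean and its set $Y$ has at least $\Gamma m^2/(8\log n)$ pairs not found in earlier kept runs. Stop when $J$ runs have been kept, and let $U$ be the union of the sets $Y$ of the kept runs.

If $G_0$ is favorable, Lemma~\ref{lem:new} shows that each run examined is kept with conditional probability at least $\alpha/2$. Since $J=o(\Delta)$, we keep $J$ runs with overall probability at least $\alpha-o(1)$. In that case
\[
\frac{\Delta}{4n}\,|U|\geq\frac{\Delta}{4n}\cdot\frac{J\,N\tau K\,m^2}{8\log n}
=\Omega\!\left(\frac{3^L\Delta^2n}{qK\log^3n}\right)
=\Omega\big(q^{0.18}n\big).
\]
The last step uses $3^L/q\geq q^{0.58}$, $K\leq q^{0.1}\Delta^2$ and $\log^3 n\leq q^{0.3}$. In particular, $\frac{\Delta}{4n}|U|\geq3sn$.

On the other hand, $U$ is disjoint from $G_0$, because the kept runs are clean. Fix the tapes, which are independent of $G_0$. Then $U$ is determined by the state after $G_0$ and by $\Delta$ bits telling which runs were kept. A fixed set of pairs with $\frac{\Delta}{4n}|U|\geq3sn$ avoids $G_0$ with probability at most $e^{-3sn}$. So we keep $J$ runs with probability at most $2^{sn+\Delta}e^{-3sn}=o(1)$, a contradiction.

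The run is therefore clean with probability $o(1)$. With Lemma~\ref{lem:clean}, this proves Theorem~\ref{thm:lower}.

\section{A Matching Algorithm}
\label{sec:upper}

This section shows that Theorem~\ref{thm:lower} is optimal up to the constant in the exponent. Its notation is independent of the previous two sections.

\begin{theorem}
\label{thm:upper}
For $n\geq4$ and $2\leq\Delta<n$, there is a random oracle algorithm with $O(n\log^2n)$ bits and $\Delta^2\cdot2^{O(\sqrt{\log\Delta})}\log^3n$ colors against which every adversary wins with probability at most $1/n$.
\end{theorem}

As in an adaptive cuckoo filter, each vertex has its own hash index. We need a vertex never to return to an old index, and we need few different indices to be in use at any one time.

\subsection{Hash Indices}

Let $\lambda=\lceil\sqrt{\log\Delta}\rceil$ and $\kappa=2^\lambda$. A \defn{signature} is a nonincreasing sequence $\pi=(k_1,\ldots,k_p)$ of powers of two, each at least $\kappa$, whose product $|\pi|$ is at most $\Delta$. Thus $0\leq p\leq\lambda$. We write $\pi_i=(k_1,\ldots,k_i)$, so that $\pi_0$ is empty and $|\pi_0|=1$.

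Let $\Lambda\leq\Delta$ be the number of signatures. Taking logarithms turns a signature into a partition of an integer that is at most $\log\Delta$. An integer $x$ has $2^{O(\sqrt x)}$ partitions~\cite{Erdos42}, so $\Lambda=2^{O(\sqrt{\log\Delta})}$.

Cut the stream into \defn{epochs} of $B=\lceil n/\Lambda\rceil$ edges. There are at most $\Lambda\Delta$ epochs. For each signature $\pi$, group the epochs into consecutive \defn{$\pi$-periods} of $|\pi|$ epochs each. A period is \emph{current} if it contains the most recent edge.

\paragraph{Marks.}
Each edge gives both of its endpoints a $\pi_0$-\defn{mark}. For $i\geq1$, a vertex receives a $\pi_i$-mark when it receives its $k_i$th $\pi_{i-1}$-mark within one $\pi_{i-1}$-period. It thus receives at most $k_i$ such marks in a $\pi_i$-period.

By induction, each $\pi$-mark of $v$ accounts for $|\pi|$ edges at $v$ in the same $\pi$-period, and different $\pi$-marks of $v$ account for different edges. Hence a $\pi$-period has at most $2B$ $\pi$-marks over all vertices. For every $\pi$, the algorithm stores the vertex and time of each $\pi$-mark of the current $\pi$-period. This takes $O(\Lambda B\log n)=O(n\log n)$ bits.

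\paragraph{The signature of a vertex.}
Start with the empty signature $\pi$, and let $c$ be the number of $\pi$-marks of $v$ in the current $\pi$-period. If $c\geq\kappa$, append to $\pi$ the largest power of two that is at most $c$, and repeat. Otherwise stop, and say that $v$ has signature $\pi$ and \defn{count} $c$.

On a legal stream, the two observations about marks show that $\pi$ is nonincreasing and $|\pi|\leq\Delta$. For each $1\leq i\leq p$, the current $\pi_{i-1}$-period contains a $\pi_i$-mark of $v$ and fewer than $2k_i$ of its $\pi_{i-1}$-marks.

\paragraph{Labels.}
Let $H=2^\lambda\lceil6\ln n\rceil$, and call each $g\in[H]$ a \defn{copy}. For each signature $\pi$, each copy $g$ and each $2\leq i\leq p$, the oracle gives every $\pi_{i-2}$-period an independent uniform \defn{label} in $[4k_i]$.

Let $v$ have signature $\pi$. For each $2\leq i\leq p$, consider the earlier $\pi_{i-2}$-periods, inside the current $\pi_{i-1}$-period, in which $v$ received a $\pi_{i-1}$-mark. Copy $g$ \defn{passes} level $i$ if none of these has the same label as the current $\pi_{i-2}$-period. Let $g$ be the first copy that passes all levels. Then $v$ \defn{holds} the hash index
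\[
\big(\pi,\ g,\ c,\ \text{the number of the current $\pi$-period},\ \text{the current labels of copy $g$ for $i=2,\ldots,p$}\big).
\]
If no copy passes all levels, or if an illegal stream puts a component out of range, then $v$ holds no index.

\begin{lemma}
\label{lem:noreturn}
On any stream, legal or not, a vertex holds a given index during at most one epoch.
\end{lemma}
\begin{proof}
Suppose that $v$ holds the same index at two times. They lie in the same $\pi$-period, which settles the case $p=0$. If $p\geq1$, then at both times the $c$th $\pi$-mark of $v$ in this period lies in the current $\pi_{p-1}$-period. So the times lie in the same $\pi_{p-1}$-period.

Now suppose that they lie in the same $\pi_{i-1}$-period, where $2\leq i\leq p$, but in different $\pi_{i-2}$-periods. The earlier of these contains a $\pi_{i-1}$-mark of $v$. Since $g$ passes level $i$ at the later time, the two labels differ. This contradicts the equality of the indices. Descending to $i=2$ proves the lemma.
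\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Let $M_\pi$ be the number of possible indices with signature $\pi$. Writing $k_1=1$ when $\pi$ is empty, we have
\[
M_\pi\leq H\kappa\left\lceil\frac{\Lambda\Delta}{|\pi|}\right\rceil\prod_{i=2}^p4k_i\leq\frac{2H\kappa4^\lambda\Lambda\Delta}{k_1}.
\]
For each index $j$ with signature $\pi$, the oracle provides an independent random function $h_j:V\to[\Lambda\Delta M_\pi]$.

An index $j$ is \defn{open} for $v$ if some continuation of the stream, legal or not, makes $v$ hold $j$ in a later epoch. This is determined by the time, the stored marks and the labels. By Lemma~\ref{lem:noreturn}, if $j$ is open for $v$ then $v$ has not yet held $j$.

\paragraph{Insert.}
On an edge $uv$, update the marks and keep the edge until its epoch ends. Also store it permanently if some index $j$ is open for both endpoints and has $h_j(u)=h_j(v)$.

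\paragraph{Query.}
A vertex $v$ holding index $j$ goes to the bin $(\pi,g,c,h_j(v))$. Color the subgraph induced by each bin greedily, in a fixed vertex order, with a separate palette for each bin. If some vertex holds no index, report a constant coloring.

\medskip
The algorithm has all the edges that it needs. Two vertices in the same bin hold the same index $j$ and have the same value of $h_j$. If an edge between them arrived in an earlier epoch, then $j$ was open for both at that time, so the edge was stored. The coloring is therefore proper whenever every vertex holds an index. It is also a function of the stream, the past and current labels, and the values $h_j(v)$ for which $v$ holds $j$. The adversary learns nothing else about the oracle.

We first analyze the algorithm without limits on its memory or palettes.

\begin{lemma}
\label{lem:whp}
With probability at least $1-1/n$, every vertex always holds an index, and every vertex has at most $3\log n$ permanently stored edges.
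\end{lemma}
\begin{proof}
Fix a vertex $v$, a signature $\pi$ and an epoch. Reveal labels when their period begins, with longer periods first. Consider the moment when the level-$i$ labels for this epoch are revealed. The earlier periods against which they are compared are already determined. If there are at least $2k_i$ of them, then $v$ cannot have signature $\pi$ in this epoch, and we count all copies as passing. Otherwise each copy passes independently with probability at least $1/2$. The probability that no copy passes all levels is thus at most $(1-2^{-\lambda})^H\leq n^{-6}$. There are at most $n^4$ choices of vertex, signature and epoch.

For the second claim, fix $v$, all labels, and all values $h_j(v)$. For $u\neq v$, reveal $h_j(u)$ when $u$ first holds $j$, or at the end of the stream if it never does. Call $(u,j)$ a \defn{candidate} if the edge $uv$ arrived while $j$ was open for $u$. Whether $(u,j)$ is a candidate is settled before $h_j(u)$ is revealed. View each candidate as a coin that is heads if $h_j(u)=h_j(v)$. The total weight is at most $\Delta\sum_\pi M_\pi/(\Lambda\Delta M_\pi)=1$. Each permanently stored edge at $v$ requires its own head. By Lemma~\ref{lem:coins}(b), there are more than $3\log n$ with probability at most $en^{-3}$.

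The total failure probability is at most $(1+e)n^{-2}\leq1/n$.
\end{proof}

On the event of Lemma~\ref{lem:whp}, the algorithm uses $O(n\log^2n)$ bits. A vertex with signature $\pi$ has fewer than $\max\{\kappa,2k_1\}$ edges in the current epoch, so its bin needs $O(\kappa k_1\log n)$ colors. The total number of colors is
\[
\sum_\pi H\kappa\cdot\Lambda\Delta M_\pi\cdot O(\kappa k_1\log n)
=O\big(\Lambda^3H^2\kappa^34^\lambda\Delta^2\log n\big)
=\Delta^2\cdot2^{O(\sqrt{\log\Delta})}\log^3n .
\]
The actual algorithm gives up if it would exceed these bounds on memory or colors. This proves Theorem~\ref{thm:upper}.

\appendix
\section{Symbol Table}
\label{sec:symbols}

The table lists the notation of Sections~\ref{sec:adversary} and~\ref{sec:lower}.

\begin{center}
\begin{tabular}{|c|l|}
\hline
Symbol & Meaning\\
\hline\hline
$sn$, $K$ & Bits of memory and number of colors\\ \hline
$L$, $W$, $N$ & Depth, arity and number of leaves of the tree\\ \hline
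$q$ & $2^L$; a leaf has about $n/q$ active vertices\\ \hline
$G_0$ & The hidden random graph\\ \hline
$A_\nu$ & The active set of node $\nu$\\ \hline
$m$, $\tau$, $d$ & Group size, rounds per leaf, and degree limit per leaf\\ \hline
$\Gamma$ & The number of groups in a clean run\\ \hline
$Y_\ell$, $Y$ & The pairs inside the groups of leaf $\ell$, and of the whole run\\ \hline
$J$, $\cS$ & The number of runs to keep, and the list of bins\\ \hline
$P_\ell(S)$ & The vertices that use bin $S$ at leaf $\ell$\\ \hline
$y_t$, $\hat y_t$ & The probability of a clean run with a later use, and its estimate\\ \hline
$D_\nu(S)$ & The vertices whose chance of using $S$ is lost during $\nu$\\ \hline
$X(S)$ & The vertices of $S$ whose incidence is irregular\\ \hline
$T_\mu(S)$ & The part of $S$ left for child $\mu$ by its earlier siblings\\ \hline
$R_\mu$, $C_\mu$ & The vertices removed at $\mu$, and the forgotten vertices of $\mu$\\ \hline
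\end{tabular}
\end{center}

\end{document}
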